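\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
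\newcommand{\area}{\operatorname{ar}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\Proof}{\noindent{\bf Proof}. }
\newcommand{\Qed}{\hfill$\Box$\vskip 3mm}

\begin{document}
\title{Double elliptic units and Bianchi threefolds\\ over arbitrary imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

Let $K=\Q(\sqrt{-d})\subset\C$ be an imaginary quadratic field, with ring of integers $\cO$ and class number $h_K$. Denote by $K_\cF$ the ray class field of an ideal $\cF$, and put $G_\cF=\Gal(K_\cF/K)$.

In \cite{G2} Goncharov attached to torsion points $a_1,a_2,a_3$ of an elliptic curve $E$, with sum zero, a {\it double elliptic unit} $\theta_E(a_1,a_2,a_3)$ in the Bloch group. For $d=1,3$ and a prime ideal $\cP$, let $\cC_2(\cP)$ be the span of these elements for the $\cP$-torsion points of $\C/\cO$. His main theorem (\cite{G2}, Theorem 1.2) is the isomorphism
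\begin{equation}\label{gon}
H^2_\cusp(\Gamma_1(\cP),\Q)\;\cong\;{\rm Coker}\Bigl(\cC_2(\cP)\stackrel{\delta}{\lra}\Lambda^2\cO_{K_\cP}^*\otimes\Q\Bigr),\qquad d=1,3.
\end{equation}
The proof uses that every $2$-cell of the Bianchi tessellation is equivalent to the triangle $(0,1,\infty)$, which is special to these two fields. The extension to other fields is posed as a problem in Section 5.5 of \cite{G2}.

Malkin \cite{M} extended the underlying map of complexes to all weights, for $d=1,3$, in the Hodge realization and modulo lower depth. Lecouturier, Sharifi, Shih and Wang \cite{LSSW} treat every $K$, and map the homology of a Bianchi threefold to $K_2$ of a ray class field. That group is torsion, so their map does not see (\ref{gon}). As far as we know, no isomorphism of type (\ref{gon}) has been proved for any other field.

\vskip 3mm
We obtain the following results.

\begin{itemize}
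\item There is an isomorphism of type (\ref{gon}) for {\it every} $K$ and {\it every} level $\cN\neq\cO$. It involves units ramified at one auxiliary prime, and all but finitely many primes can serve. We also compute the kernel of $\delta$ (Theorem \ref{main}).

\item For the five Euclidean fields and prime level, (\ref{gon}) holds with no auxiliary prime (Theorem \ref{euclid}).

\item For all but finitely many $K$, the statement with no auxiliary prime is false, however one defines the double units (Proposition \ref{necessary}).

\item Double elliptic units satisfy an inhomogeneous relation for each ideal tetrahedron (Theorem \ref{tetra}). This disproves Conjecture 5.13 of \cite{G2} and solves Problem 5.14 there.
\end{itemize}

\subsection{Double elliptic units for an arbitrary imaginary quadratic field}\label{s12}

\paragraph{The modular threefold and its complex.}
A {\it coset} in a $K$-vector space is a set $X=x+L$, where $L$ is an $\cO$-lattice. Its {\it order} is the annihilator of $x$ modulo $L$. Let $\A$ be the ring of finite adeles of $K$. The group $GL_n(\A)$ acts on the cosets in $K^n$, through their closures in $\A^n$, and is transitive on those of a given order.

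Throughout the paper $\cN$ is an ideal different from $0$ and $\cO$. Let $S_\cN$ be the set of cosets of order $\cN$ in $K^2$, let ${\cal H}_3$ be the hyperbolic space, and put
$$
\cY_1(\cN):=GL_2(K)\backslash (S_\cN\times{\cal H}_3).
$$
This orbifold has $h_K$ components, one of which is $\Gamma_1(\cN)\backslash{\cal H}_3$. We identify the cusps of ${\cal H}_3$ with the lines in $K^2$ by $(a,b)\mapsto a/b$, and set
$$
M_k:=\Bigl(\Q[S_\cN]\otimes\Lambda^{k+1}\Q[{\mathbb P}^1(K)]\Bigr)_{GL_2(K)}.
$$
Thus $M_k$ is spanned by ideal simplices $(X;\ell_0,\ldots,\ell_k)$ in $\cY_1(\cN)$. With the usual boundary $\partial$ we get a complex. Its first homology is $H^2_\cusp(\cY_1(\cN),\Q)$, see Section \ref{s42}. In Section 2 we construct a map of complexes
\begin{equation}\label{chain}
\begin{array}{ccc}
M_2&\stackrel{\partial}{\lra}&M_1\\[1mm]
\downarrow\theta_2&&\downarrow\theta_1\\[1mm]
B_2(\overline\Q)_\Q&\stackrel{\delta}{\lra}&\Lambda^2\C^*_\Q .
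\end{array}
\end{equation}
On the triangles considered in \cite{G2}, the map $\theta_2$ gives the elements $\theta_E(a_1,a_2,a_3)$. On any other triangle it is an explicit finite sum of such elements.

\paragraph{Geodesics of determinant $\cQ$.}
Let $\cQ$ be either $\cO$ or a prime not dividing $\cN$. Put
$$
G:=G_{\cN\cQ},\qquad H:=\Gal(K_{\cN\cQ}/K_\cN),
$$
$$
X_\cQ:=\{(a,b)\in\cO^2\;|\; a\equiv b\equiv1 \bmod\cN,\ \ a\equiv b\bmod\cQ\}\in S_\cN .
$$
Write $[X]$ for the geodesic $(X;0,\infty)\in M_1$. For ideles $s,s'$, the geodesic $[\diag(s,s')X_\cQ]$ depends only on their images in $G$. We call it a {\it geodesic of determinant} $\cQ$. For $\cQ=\cO$ it is a Manin symbol. We obtain a linear map
$$
j:\Q[G]\otimes\Q[G]\lra M_1,\qquad s\otimes s'\longmapsto[\diag(s,s')X_\cQ].
$$

Call a character of $G$ {\it admissible} if it is ramified at some prime and is non-trivial on the decomposition group of every prime dividing $\cN$. Let $\epsilon\in\Q[G]$ be the sum of the idempotents of the admissible characters.

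\begin{definition}\label{def}
Set $W_\cQ:=j(\epsilon\Q[G]\otimes\epsilon\Q[G])$, and
$$
\cC_1(\cN,\cQ):=\epsilon\,(\cO^*_{K_{\cN\cQ}}\otimes\Q),\qquad
\cC_2(\cN,\cQ):=\{\theta_2(z)\;|\; z\in M_2,\ \partial z\in W_\cQ\}.
$$
\end{definition}

So $\cC_1(\cN,\cQ)$ consists of the units with trivial norm to the Hilbert class field and to the decomposition fields of the primes dividing $\cN$. If $h_K=1$ and $\cP$ is prime, these conditions are empty, and $\cC_1(\cP,\cO)=\cO^*_{K_\cP}\otimes\Q$.

\begin{theorem}\label{main}
Let $K$ be any imaginary quadratic field and $\cN\ne 0,\cO$ any ideal. Then $\cC_2(\cN,\cQ)\subset B_2(K_{\cN\cQ})_\Q$, and for all but finitely many primes $\cQ$ there is an exact sequence
$$
0\lra K_3(K_\cN)_\Q\lra\cC_2(\cN,\cQ)\stackrel{\delta}{\lra}\bigl(\Lambda^2\cC_1(\cN,\cQ)\bigr)^H\lra H^2_\cusp(\cY_1(\cN),\Q)\lra0 .
$$
The map to cohomology sends $\theta_1(w)$, for $w\in W_\cQ$, to the class of the cycle $w$. For the remaining primes $\cQ\nmid\cN$, and for $\cQ=\cO$, the same holds except that this map need not be onto.
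\end{theorem}

The proof has two halves. The wedge products of elliptic units given by a basis of $W_\cQ$ are linearly independent; this comes from Kronecker's limit formula. The cycles in $W_\cQ$ span the homology; this comes from Weil's bound for Kloosterman sums.

\subsection{The Euclidean fields}

Let $d=1,2,3,7$ or $11$. The faces of the Bianchi tessellation are ideal triangles, quadrilaterals and hexagons, and its $3$-cells are translates of one ideal polyhedron ${\mathbb B}_d$ (see \cite{C}, or Section 4.2 of \cite{G2}). We shall see that the value of $\theta_2$ on a face does not depend on how the face is triangulated. Let $\cC_2(\cP)$ be the span of these values for the faces in $\cY_1(\cP)$. For $d=1,3$ it is the space in (\ref{gon}). Let $\alpha(K_\cP)\subset\cC_2(\cP)$ be spanned by the values on the boundaries of the $3$-cells.

\begin{theorem}\label{euclid}
Let $d=1,2,3,7$ or $11$, and let $\cP$ be a prime ideal.

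a) One has $\cC_2(\cP)\subset B_2(K_\cP)_\Q$, and the isomorphism (\ref{gon}) holds.

b) Assume that the vertices of ${\mathbb B}_d$ are distinct modulo $\cP$, and that there are at most $\Nm\cP$ of them. Then $\alpha(K_\cP)=K_3(K_\cP)_\Q$.

c) For $d=1,3$ the assumption of b) holds unless $\Nm\cP\in\{2,3,5\}$. In these exceptional cases $\cC_2(\cP)=0$.
\end{theorem}

Part a) supplies the elements attached to quadrilaterals which are predicted in Section 5.5 of \cite{G2}. Conjecture 5.13 of \cite{G2} asserts that $\alpha(K_\cP)=0$ for $d=1,3$. So it is true exactly when $\Nm\cP\in\{2,3,5\}$. Problem 5.14 there asks for the determination of a certain map
$$
H^1_\cusp(\Gamma_1(\cP),\Q)\lra\bigl(\cC_2(\cP)\cap K_3(K_\cP)_\Q\bigr)/\alpha(K_\cP).
$$
By b) and c) its target is always zero. Finally, outside the exceptional cases the summand $K_3(K_\cP)_\Q$ can be deleted from Corollary 1.3 of \cite{G2}.

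\subsection{The role of the auxiliary prime}

One might hope for (\ref{gon}) in every field, with $K_\cP$ itself and a suitable space $\cC_2(\cP)$. This possibility is raised at the end of \cite{G2}. It fails for reasons of dimension.

\begin{proposition}\label{necessary}
For all but finitely many $K$ there is a prime ideal $\cP$ such that
$$
\dim H^2_\cusp(\cY_1(\cP),\Q)>\dim\Lambda^2\cO^*_{K_\cP}\otimes\Q .
$$
An example with $h_K=1$ is $K=\Q(\sqrt{-43})$, $\cP=(3)$.
\end{proposition}

{\bf Conclusion.} {\it In every imaginary quadratic field, the cuspidal cohomology measures the gap between the exterior square of the units and the coboundaries of double elliptic units. In general one has to leave the ray class field of the level to see all of it, and one more prime is enough.}

\vskip 3mm
We do not treat the level $\cN=\cO$. The finite set of primes excluded in Theorem \ref{main} depends on $K$ and $\cN$, and we do not make it explicit.

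\section{From ideal triangles to the Bloch complex}

\subsection{The Bloch complex of a number field}

We write $F^*_\Q=F^*\otimes\Q$ additively, and denote the Bloch--Wigner dilogarithm by $\cL_2$. For a number field $F$ the group $K_2(F)$ is torsion, so Suslin's theorem \cite{Su} gives an exact sequence
$$
0\lra K_3(F)_\Q\lra B_2(F)_\Q\stackrel{\delta}{\lra}\Lambda^2F^*_\Q\lra0,\qquad\delta\{x\}=(1-x)\wedge x .
$$
Combining it with Galois descent for $K_3\otimes\Q$ and Borel's theorem \cite{Bo}, we get three standard facts.

\begin{itemize}
\item[(B1)] An element $\beta\in B_2(\overline\Q)_\Q$ is determined by $\delta\beta$ and the numbers $\cL_2(\sigma\beta)$, $\sigma\in\Gal(\overline\Q/K)$.
\item[(B2)] If $\beta$ is fixed by $\Gal(\overline\Q/F)$ and $\delta\beta\in\Lambda^2F^*_\Q$, then $\beta\in B_2(F)_\Q$.
\item[(B3)] The map $\beta\mapsto(\cL_2(s\beta))_{s\in G_\cF}$ identifies $K_3(K_\cF)\otimes\R$ with the regular representation of $G_\cF$.
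\end{itemize}

\subsection{Elliptic units and Kronecker series}

Put $e(z)=\exp(2\pi i\,{\rm Re}\,z)$. For a lattice $L$ in $\C^n$, let $\vol L$ be its covolume, and $L^\vee$ the lattice of $\C$-linear forms $\nu$ with $e(\nu(L))=1$.

Let $A=z+\Lambda$ be a coset in $K$. If $0\notin A$, let $\theta(A)\in\C^*_\Q$ be the value of the Siegel function of $\C/\Lambda$ at $z$; it is denoted $\theta_E(z)$ in \cite{G2}. If $0\in A$, put $\theta(A)=\frac1{12}\Delta(\Lambda)\in\C^*_\Q$, where $\Delta$ is the discriminant function. We use the following classical properties (\cite{KL}, Chapters 2 and 11; \cite{dS}, Chapter II).

\begin{itemize}
\item[(U1)] If $A$ is a disjoint union of finitely many cosets $A_i$, then $\theta(A)=\sum\theta(A_i)$.
\item[(U2)] For $\alpha\in K^*$ one has $\theta(\alpha A)=\theta(A)$ if $0\notin A$, and $\theta(\alpha A)=\theta(A)-\alpha$ if $0\in A$.
\item[(U3)] If $A$ has order $\cF\ne\cO$, then $\theta(A)\in(K_\cF^*)_\Q$. For an idele $s$ one has $s\,\theta(A)=\theta(sA)$, and $\theta(sA)-\theta(A)$ is a unit.
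\end{itemize}

Here the reciprocity map is normalized so that, in the main theorem of complex multiplication, an automorphism inducing $s$ on $K^{ab}$ carries $\C/\Lambda$ to $\C/s\Lambda$, and the torsion point $A$ to $sA$.

The function $g=\log|\theta|$ extends to the Green function of $\C/\Lambda$, whose Fourier series is
\begin{equation}\label{green}
g(z)=-\frac1{2\pi\vol\Lambda}\sum_{\gamma\in\Lambda^\vee-0}\frac{e(\gamma z)}{|\gamma|^2}.
\end{equation}
The next Kronecker series is
$$
\cK(A):=\frac1{(\vol\Lambda)^2}\sum_{\gamma\in\Lambda^\vee-0}\frac{e(\gamma z)}{|\gamma|^4}.
$$
It is invariant under $K^*$. So for $A$ of any order $\cF$, property (B3) defines an element
$$
\xi(A)\in K_3(K_\cF)\otimes\R\qquad\mbox{by}\qquad\cL_2(s\,\xi(A))=\cK(sA),\quad s\in G_\cF .
$$
It satisfies $s\,\xi(A)=\xi(sA)$. Rationality results for such elements go back to Deninger \cite{D}; we do not need them.

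For a vector $v$ in a representation of a finite abelian group, $v_\chi$ denotes its component in the $\chi$-eigenspace of the complexification.

\begin{lemma}\label{nonzero}
Let $A$ have order $\cF\neq\cO$, and let $\chi$ be a character of $G_\cF$.

a) If $\chi$ is non-trivial on the decomposition group of each prime dividing $\cF$, then $\theta(A)_\chi$ spans the $\chi$-eigenspace of $\cO_{K_\cF}^*\otimes\C$.

b) One has $\xi(A)_\chi\neq0$ for every $\chi$.
\end{lemma}

\Proof Put $Z(u,A)=(\vol\Lambda)^u\sum_{a\in A}|a|^{-2u}$. Kronecker's second limit formula and Epstein's functional equation give
$$
Z'(0,A)=-2\log|\theta(A)|,\qquad Z'(-1,A)=-\pi^{-3}\cK(A).
$$
As $a$ runs through $A$, the ideal $a\cF\Lambda^{-1}$ runs through the integral ideals of a ray class modulo $\cF$, with constant multiplicity. Hence $\sum_{s\in G_\cF}\overline\chi(s)Z(u,sA)$ is a nowhere vanishing entire function times
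$$
L(u,\chi')\prod_{\cP|\cF}\bigl(1-\chi'(\cP)\Nm\cP^{-u}\bigr).
$$
Here $\chi'$ is the primitive ideal character attached to $\chi$ or $\overline\chi$. The function $L(u,\chi')$ has a simple zero at $u=-1$, and also at $u=0$ when $\chi\ne1$. The finite product is non-zero at $u=-1$. In case a) it is non-zero at $u=0$ as well. This proves b), and shows that $\theta(A)_\chi\neq0$ in a). By (U3) this vector lies in the $\chi$-eigenspace of the units, which is a line by Dirichlet's theorem.\Qed

\subsection{The dilogarithm of $\theta_E(a_1,a_2,a_3)$}

We recall what we need from Goncharov's construction (\cite{G1}, Theorem 6.14; \cite{G2}, Theorems 2.4 and 2.10). For an elliptic curve $E$ over $\overline\Q\subset\C$ there is a homomorphism $h:\Lambda^3\overline\Q(E)^*\to B_2(\overline\Q)_\Q$. It vanishes if one argument is constant. It is given by an explicit sum of cross-ratios, so it commutes with isomorphisms and with Galois conjugation. Up to a non-zero absolute constant, $\cL_2(h(f_1\wedge f_2\wedge f_3))$ equals
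\begin{equation}\label{chow}
\int_{E(\C)}\log|f_1|\;d\log|f_2|\wedge d\log|f_3| .
\end{equation}
(The integral of the form $r_2$ in {\it loc.\ cit.} reduces to (\ref{chow}), since $d\arg f\wedge d\arg f'=d\log|f|\wedge d\log|f'|$ on a curve.) Let $b_1,b_2,b_3\in E[N]$, and put $a_i=b_{i+1}-b_i$, with indices modulo $3$. Then
$$
\theta_E(a_1,a_2,a_3):=-N^{-5}\sum_{x\in E[N]}h(f_{b_1,x}\wedge f_{b_2,x}\wedge f_{b_3,x}),\qquad{\rm div}f_{b,x}=N(b)-N(x).
$$
This element is skew-symmetric in the $a_i$, and
\begin{equation}\label{key}
\delta\,\theta_E(a_1,a_2,a_3)=\sum_{i\bmod3}\theta_E(a_i)\wedge\theta_E(a_{i+1}).
\end{equation}
If some $a_i$ is zero, both sides of (\ref{key}) vanish, whatever value is given to $\theta_E(0)$.

For $E=\C/\Lambda$ and arbitrary points $b_i$, put
$$
\cG_\Lambda(b_1,b_2,b_3):=\int_Eg(t-b_1)\;dg(t-b_2)\wedge dg(t-b_3).
$$

\begin{lemma}\label{dilog}
The function $\cG_\Lambda$ is integrable on $E^3$ and continuous outside $b_1=b_2=b_3$. Its Fourier series is
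\begin{equation}\label{fourier}
-\frac1{2\pi(\vol\Lambda)^2}\sum_{\substack{\gamma_1+\gamma_2+\gamma_3=0\\ \gamma_i\in\Lambda^\vee-0}}\frac{{\rm Im}(\overline\gamma_2\gamma_3)}{|\gamma_1\gamma_2\gamma_3|^2}\;e(-\gamma_1b_1-\gamma_2b_2-\gamma_3b_3).
\end{equation}
At torsion points $\cL_2(\theta_E(a_1,a_2,a_3))=c_0\,\cG_\Lambda(b_1,b_2,b_3)$, where $c_0\neq0$ is an absolute constant.
\end{lemma}

\Proof One has $g\in L^3$ and $dg\in L^{3/2}$, and both are smooth away from $0$. Integrability and (\ref{fourier}) follow from Fubini's theorem and (\ref{green}). H\"older's inequality gives continuity where $b_2\ne b_3$. By Stokes' theorem, the form $\int g_1\,dg_2\wedge dg_3$ is alternating on the span of the constants and the translates of $g$; in particular it vanishes if one argument is constant. So $\cG_\Lambda$ is alternating, and is continuous wherever two of the $b_i$ differ.

Up to an additive constant, $\log|f_{b,x}(t)|=N(g(t-b)-g(t-x))$. By (\ref{chow}), the number $\cL_2(\theta_E(a_1,a_2,a_3))$ is therefore a non-zero absolute constant times the average over $x\in E[N]$ of
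$$
\cG_\Lambda(b_1,b_2,b_3)-\cG_\Lambda(x,b_2,b_3)-\cG_\Lambda(b_1,x,b_3)-\cG_\Lambda(b_1,b_2,x).
$$
Since $g$ is even, $\cG_\Lambda(x,b_2,b_3)$ changes sign under $x\mapsto b_2+b_3-x$. So its average is zero, and likewise for the last two terms.\Qed

\subsection{The map of complexes}

We pass from unimodular simplices to arbitrary ones by summing over the fibers of an isogeny, as is customary for Eisenstein cocycles (see \cite{Sc}, \cite{SV}).

\paragraph{Geodesics.}
Let $X=x+L\in S_\cN$; note that $0\notin X$. Given independent linear forms $\lambda,\mu$ on $K^2$, write $(\lambda,\mu)(X)$ as a finite disjoint union of products of cosets $A_i\times B_i$, and put
$$
\Theta(X;\lambda,\mu):=\sum_i\theta(A_i)\wedge\theta(B_i).
$$
This is well defined by (U1). By (U2),
\begin{equation}\label{scale}
\Theta(X;\alpha\lambda,\mu)=\Theta(X;\lambda,\mu)-\alpha\wedge\theta\bigl(\mu(X\cap\ker\lambda)\bigr),\qquad\alpha\in K^*,
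\end{equation}
where $\theta(\emptyset)=0$. The last factor does not depend on $\mu$, again by (U2).

Fix representatives of the ideal classes. For a geodesic $(X;\ell,\ell')$, choose $\lambda,\mu$ with kernels $\ell,\ell'$ so that $\lambda(L)$ and $\mu(L)$ are among these representatives. They are unique up to roots of unity. Put $\theta_1(X;\ell,\ell')=\Theta(X;\lambda,\mu)$. This defines $\theta_1$ on $M_1$. If $X$ meets neither $\ell$ nor $\ell'$, then by (\ref{scale}) any $\lambda,\mu$ with these kernels give the same value. This applies to all geodesics of determinant $\cQ$.

\paragraph{Triangles.}
Given distinct lines $\ell_1,\ell_2,\ell_3$, choose linear forms $\lambda_i$ with kernels $\ell_i$ and $\lambda_1+\lambda_2+\lambda_3=0$. Choose a fractional ideal $\Lambda$ so small that $L':=(\lambda_1,\lambda_2)^{-1}(\Lambda^2)$ lies in $L$. Put
\begin{equation}\label{triangle}
\theta_2(X;\ell_1,\ell_2,\ell_3):=\sum_{y\in X/L'}\theta_{\C/\Lambda}\bigl(\lambda_1(y),\lambda_2(y),\lambda_3(y)\bigr).
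\end{equation}

Let $\nu$ be a non-zero linear form on $\C^2$. The affine line $\nu=1$ has a complex coordinate, unique up to translation, in which the vector from $p$ to $p'$ is $\det(p,p')$. Denote by $S_\nu(\ell_1,\ell_2,\ell_3)$ the signed area of the triangle cut out on this line by the $\ell_i\otimes_K\C$. If $\nu$ vanishes on one of the $\ell_i$, in particular if $\nu=0$, put $S_\nu=0$. Clearly $S_{\gamma\nu}=|\gamma|^{-4}S_\nu$.

\begin{proposition}\label{map}
The element (\ref{triangle}) does not depend on the choices made, and defines a map $\theta_2$ for which (\ref{chain}) commutes. Moreover:

a) If $\sigma\in\Gal(\overline\Q/K)$ acts on $K^{ab}$ as the idele $s$, then $\sigma\theta_2(X;\ell_1,\ell_2,\ell_3)=\theta_2(sX;\ell_1,\ell_2,\ell_3)$. In particular the image of $\theta_2$ is fixed by $\Gal(\overline\Q/K_\cN)$.

b) One has $\cL_2(\theta_2(x+L;\ell_1,\ell_2,\ell_3))=c\,\Phi(x)$, where $c=-c_0/\pi$, and $\Phi$ is the integrable function on $\C^2/L$ which is continuous outside $0$ and has Fourier series
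\begin{equation}\label{Phi}
\frac1{\vol L}\sum_{\nu\in L^\vee}S_\nu(\ell_1,\ell_2,\ell_3)\,e(\nu(x)).
\end{equation}
\end{proposition}

\Proof Each pair $(\lambda_i,\lambda_{i+1})$ maps $L'$ onto $\Lambda^2$. So by (\ref{key}) the coboundary of (\ref{triangle}) is $\sum_i\Theta(X;\lambda_i,\lambda_{i+1})$. If one $\lambda_i$ is rescaled, the two corrections given by (\ref{scale}) cancel. Hence this sum equals $\theta_1\partial(X;\ell_1,\ell_2,\ell_3)$.

Next put $a_i=\lambda_i(x)$ in (\ref{fourier}). The exponential becomes $e(\nu(x))$, where $\nu=\gamma_1\lambda_1-\gamma_3\lambda_2\in L'^\vee$. With $J=\det(\lambda_1,\lambda_2)$ we have
$$
\det(\nu,\lambda_1)=\gamma_3J,\qquad\det(\nu,\lambda_2)=\gamma_1J,\qquad\det(\nu,\lambda_3)=\gamma_2J .
$$
So the terms of (\ref{fourier}) correspond to those $\nu\in L'^\vee$ which vanish on no $\ell_i$. The points $p_i$ cut out on the line $\nu=1$ satisfy
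$$
\det(p_i,p_k)=\frac{\det(\lambda_i,\lambda_k)}{\det(\nu,\lambda_i)\det(\nu,\lambda_k)} .
$$
Thus two consecutive sides of the triangle are $\gamma_2/(J\gamma_1\gamma_2\gamma_3)$ and $\gamma_3/(J\gamma_1\gamma_2\gamma_3)$, and
$$
S_\nu=\frac{{\rm Im}(\overline\gamma_2\gamma_3)}{2|J\gamma_1\gamma_2\gamma_3|^2}.
$$
Since $\vol L'=(\vol\Lambda)^2/|J|^2$, the series (\ref{fourier}) is $-1/\pi$ times the series (\ref{Phi}) for $L'$. Summation over the translates by $L/L'$ keeps the frequencies in $L^\vee$ and multiplies their coefficients by $[L:L']$. This proves b).

By the main theorem of complex multiplication, $\sigma$ carries the sum (\ref{triangle}) for $(X,\Lambda)$ to the sum for $(sX,s\Lambda)$. So the coboundary of (\ref{triangle}), and the dilogarithms of all its conjugates over $K$, are independent of the choices. By (B1), so is the element itself, and a) follows. It is skew-symmetric and $GL_2(K)$-invariant by construction.\Qed

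\section{Ideal tetrahedra and $K_3$}

\subsection{The relation given by a tetrahedron}

Let $T=(X;\ell_0,\ldots,\ell_3)$, where $X=x+L$ and the lines $\ell_i=\ker\lambda_i$ are distinct. Put
$$
\area_i(T):=(-1)^iS_{\lambda_i}(\ell_0,\ldots,\widehat\ell_i,\ldots,\ell_3)\,\frac{(\vol\lambda_i(L))^2}{\vol L}.
$$
This number does not depend on the scaling of $\lambda_i$. It is a normalized signed area of the horospherical section of $T$ at the vertex $\ell_i$. The four numbers have the same sign, given by the orientation of $T$, and vanish exactly when $T$ is flat.

\begin{theorem}\label{tetra}
With the absolute constant $c\ne0$ of Proposition \ref{map}, one has in $K_3(K_\cN)\otimes\R$
$$
\theta_2(\partial T)=c\sum_{i=0}^3\area_i(T)\;\xi(\lambda_i(X)).
$$
\end{theorem}

\Proof We have $\delta\theta_2(\partial T)=\theta_1(\partial\partial T)=0$. So the left side lies in $K_3(K_\cN)_\Q$, by Proposition \ref{map}a) and (B2).

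Take the alternating sum of the series (\ref{Phi}) over the four faces. If $\nu$ vanishes on no $\ell_i$, its coefficient is a multiple of the alternating sum of the areas of the four triangles spanned by four points in a plane. This is zero. The other non-zero frequencies are $\nu=\gamma\lambda_i$, where $\gamma\in\lambda_i(L)^\vee-0$. For these only the face opposite to $\ell_i$ contributes. So the alternating sum is
$$
\frac1{\vol L}\sum_i(-1)^iS_{\lambda_i}(\ldots,\widehat\ell_i,\ldots)\sum_{\gamma\in\lambda_i(L)^\vee-0}\frac{e(\gamma\lambda_i(x))}{|\gamma|^4}=\sum_i\area_i(T)\,\cK(\lambda_i(X)).
$$
Two integrable functions with the same Fourier series agree on an open set where both are continuous, and $x\ne0$ in $\C^2/L$. Hence the two sides of the theorem have the same image under $\cL_2$.

Replacing $X$ by $sX$, for an idele $s$, multiplies $\vol L$ and $(\vol\lambda_i(L))^2$ by the same factor. So it does not change $\area_i(T)$. Thus all conjugates of the two sides have the same dilogarithm, and (B3) applies.\Qed

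In particular $\theta_2$ kills the boundary of a flat tetrahedron. Therefore its value on a plane ideal polygon does not depend on the triangulation.

\vskip 3mm
{\bf Remark}. Expressions for Kronecker series at CM points by dilogarithms are due to Levin \cite{Le}; see also Sato \cite{Sa}. A related Fourier computation of a Chow dilogarithm is in Section 3.3 of \cite{MP}. The right side of Theorem \ref{tetra} has depth one, so it is invisible in the depth-graded setting of \cite{M}.

\subsection{Tetrahedra generate $K_3$}

\begin{corollary}\label{K3}
One has $\theta_2(\partial M_3)=K_3(K_\cN)_\Q$.
\end{corollary}

\Proof Let $A=1+\cN$, and let $T=(\cO\times A;\infty,t_1,t_2,t_3)$ with $t_i\in K$. Take $\lambda_0(a,b)=b$ and $\lambda_i(a,b)=a-t_ib$. Let $t_1,t_2,t_3$ tend to three non-collinear points of $\C-K$. Then the four areas $S_{\lambda_i}$ have finite non-zero limits. For $i>0$ the denominator of $t_i$ tends to infinity, so the covolume of $\lambda_i(L)=\cO+t_i\cN$ tends to zero. Therefore $\area_0(T)$ has a non-zero limit, and the other $\area_i(T)$ tend to zero.

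The elements $\xi(\lambda_i(X))$ range over a finite set. So $\xi(A)$ lies in the subspace $\theta_2(\partial M_3)\otimes\R$, which is closed and Galois stable. By Lemma \ref{nonzero}b) and (B3), the conjugates of $\xi(A)$ span $K_3(K_\cN)\otimes\R$.\Qed

\section{Geodesics of determinant $\cQ$}

We use the notation of Section \ref{s12}. Let ${\mathbb T}\subset GL_2$ be the diagonal torus, and put $n(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. For a prime $\cP$, let $\varpi_\cP$ be a uniformizer, viewed as an idele, and let $n_\cP(t)\in GL_2(\A)$ have component $n(t)$ at $\cP$ and $1$ elsewhere.

\subsection{Linear independence}

\begin{proposition}\label{basis}
The map $\theta_1$ restricts to an isomorphism $W_\cQ\stackrel{\sim}{\lra}(\Lambda^2\cC_1(\cN,\cQ))^H$.
\end{proposition}

\Proof The space $M_1$ is generated by the symbols $[X]$, subject to the relations $[\tau X]=[X]$ for $\tau\in{\mathbb T}(K)$, and $[\iota X]=-[X]$ for $\iota(a,b)=(b,a)$. The coset $X_\cQ$ is fixed by $\iota$. Its stabilizer in ${\mathbb T}(\A)$ consists of the pairs of unit ideles with $s\equiv s'\equiv1\bmod\cN$ and $s\equiv s'\bmod\cQ$. So its ${\mathbb T}(\A)$-orbit, taken modulo ${\mathbb T}(K)$, is the quotient of $G\times G$ by the diagonal copy of $H$. Hence $W_\cQ\otimes\C$ has a basis
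$$
w_{\chi,\psi}=-w_{\psi,\chi}=\frac1{|G|^2}\sum_{s,s'\in G}\overline\chi(s)\overline\psi(s')\,[\diag(s,s')X_\cQ],
$$
indexed by the unordered pairs of distinct admissible characters with $\chi\psi|_H=1$. The same pairs index a basis $u_\chi\wedge u_\psi$ of $(\Lambda^2\cC_1(\cN,\cQ))^H\otimes\C$, where $u_\chi$ spans the $\chi$-eigenspace of the units. We show that $\theta_1(w_{\chi,\psi})$ is a non-zero multiple of $u_\chi\wedge u_\psi$.

Put $A=1+\cN$. If $\cQ=\cO$, then $\theta_1(w_{\chi,\psi})=\theta(A)_\chi\wedge\theta(A)_\psi$, and Lemma \ref{nonzero}a) applies.

Let $\cQ$ be a prime of norm $q$, and put $A_r=\{a\in A\;|\; a\equiv r\bmod\cQ\}$. Then $X_\cQ$ is the disjoint union of the sets $A_r\times A_r$, so
\begin{equation}\label{sum}
\theta_1(w_{\chi,\psi})=\sum_{r\in\cO/\cQ}\theta(A_r)_\chi\wedge\theta(A_r)_\psi .
\end{equation}
One has $A_0=\varpi_\cQ A$. For $r\ne0$ one has $A_r=rA_1$, where $r$ is viewed as a local unit at $\cQ$. Such units map into $H$, so $\chi(r)\psi(r)=1$.

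Suppose first that $\chi$, and hence $\psi$, is ramified at $\cQ$. Then the term $r=0$ vanishes, and (\ref{sum}) equals $(q-1)\,\theta(A_1)_\chi\wedge\theta(A_1)_\psi$. Lemma \ref{nonzero}a) applies with $\cF=\cN\cQ$.

Suppose now that both are unramified at $\cQ$. Put $\alpha=\chi(\varpi_\cQ)$ and $\beta=\psi(\varpi_\cQ)$. Then $\theta(A_0)_\chi=\alpha\,\theta(A)_\chi$, and by (U1) $\theta(A_r)_\chi=\frac{1-\alpha}{q-1}\theta(A)_\chi$ for $r\neq0$. So (\ref{sum}) equals
$$
\alpha\beta\Bigl(1+\frac{(1-\overline\alpha)(1-\overline\beta)}{q-1}\Bigr)\;\theta(A)_\chi\wedge\theta(A)_\psi .
$$
Each of $1-\overline\alpha$ and $1-\overline\beta$ is zero or has positive real part. So their product is not a negative real number, and the scalar is non-zero. Lemma \ref{nonzero}a) applies with $\cF=\cN$.\Qed

\subsection{Cycles}\label{s42}

Let ${\cal X}_1(\cN)$ be the compactification of $\cY_1(\cN)$ by its cusps. The complex $\Lambda^{\bullet+1}\Q[{\mathbb P}^1(K)]$ is a resolution of $\Q$. So for a component $\Gamma\backslash{\cal H}_3$, the first homology of its $\Gamma$-coinvariants is the quotient of $H_1(\Gamma,\Q)$ by the images of the stabilizers of the cusps. Together with Poincar\'e duality this gives the standard identifications
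\begin{equation}\label{homology}
H_1(M_\bullet)=H_1({\cal X}_1(\cN),\Q)=H^2_\cusp(\cY_1(\cN),\Q)=H^1_\cusp(\cY_1(\cN),\Q)^\vee .
\end{equation}

\begin{lemma}\label{cycle}
One has $\partial W_\cQ=0$.
\end{lemma}

\Proof Let $X=x+L\in S_\cN$, and suppose that its second projection $B=x_2+\Lambda_2$ has order $\cN$. Put $\Lambda_1=\{a\;|\;(a,0)\in L\}$. We claim that $n(t)X=\Lambda_1\times B$ for some $t\in K$. Since $\Lambda_2$ is projective, we may assume that $L=\Lambda_1\times\Lambda_2$. Then $x_1\in\cN^{-1}\Lambda_1$, and $x_2$ generates $\cN^{-1}\Lambda_2/\Lambda_2$. So $x_1+tx_2\in\Lambda_1$ for some $t\in\Lambda_1\Lambda_2^{-1}$, which proves the claim.

Thus the cusp $(X;\infty)\in M_0$ depends only on $\Lambda_1$ and $B$. For $X=\diag(s,s')X_\cQ$, these do not change when $s$ is multiplied by a unit idele. As $\chi$ is ramified, the endpoints at $\infty$ cancel in $\partial w_{\chi,\psi}$. As $\psi$ is ramified, so do the endpoints at $0$.\Qed

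\subsection{Periods of cusp forms}

By a {\it cusp form} we mean a family $\omega=(\omega_g)_{g\in GL_2(\A)}$ of cuspidal harmonic $1$-forms on ${\cal H}_3$ which is right invariant under an open subgroup and satisfies $\gamma^*\omega_{\gamma g}=\omega_g$ for $\gamma\in GL_2(K)$. Denote right translation by $R$. By \cite{H}, the space $H^1_\cusp(\cY_1(\cN),\C)$ consists of the cusp forms invariant under the stabilizer of $X_\cO$. The pairing in (\ref{homology}) is induced by
$$
\langle\omega,[gX_\cO]\rangle=I_\omega(g):=\int_0^\infty\omega_g .
$$

By strong approximation, $\omega$ is determined by the forms $\omega_\tau$ with $\tau\in{\mathbb T}(\A)$. Each of these is invariant under translations by some fractional ideal $\fa$. In the coordinates $(z,y)\in\C\times\R_{>0}$ on ${\cal H}_3$ it has an expansion
$$
\omega_\tau=dF_\tau,\qquad F_\tau(z,y)=\sum_{m\in\fa^\vee-0}c_\tau(m)\,\kappa(|m|y)\,e(mz).
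$$
Here $\kappa(r)=2\pi rK_1(2\pi r)$, with $K_1$ the Bessel function. So $\kappa(0)=1$, $\kappa'(r)<0$ for $r>0$, and $\kappa$ decays exponentially. The form $\omega_\tau$ is bounded in the hyperbolic metric. Integrating it vertically, and applying Parseval's formula to $y\partial_yF_\tau$ at height $1/\rho$, we get
\begin{equation}\label{hecke}
|F_\tau(z,y)|\ll1+|\log y|,\qquad\sum_{\rho\le|m|\le2\rho}|c_\tau(m)|^2\ll1 .
\end{equation}
The bound of Gelbart and Jacquet \cite{GJ} towards the Ramanujan conjecture reads $c_\tau(m)\ll_\varepsilon|m|^{-1/2+\varepsilon}$ in this normalization. We use only that
\begin{equation}\label{decay}
c_\tau(m)\lra0\quad\mbox{as }|m|\to\infty .
\end{equation}

The proof of the next lemma follows the first moment method by which Luo and Ramakrishnan \cite{LR} determine a modular form from its twisted central values. Kwon \cite{Kw} has generation results for Bianchi modular symbols whose denominators are powers of a prime.

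\begin{lemma}\label{periods}
Let $\Omega$ be a finite dimensional space of cusp forms. The following holds for all but finitely many primes $\cQ$. If $\omega\in\Omega$, and for every $\tau\in{\mathbb T}(\A)$ the period $I_\omega(\tau n_\cQ(t))$ is the same for all $t$ of valuation $-1$ at $\cQ$, then $\omega=0$.
\end{lemma}

\Proof Put $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Enlarging $\Omega$, we may assume that it is stable under $R(w)$. Choose a principal congruence subgroup $U\subset GL_2(\widehat\cO)$ fixing $\Omega$. Choose a finite set $\Sigma$ of representatives for ${\mathbb T}(K)\backslash{\mathbb T}(\A)/({\mathbb T}(\A)\cap U)$, with trivial components at almost all primes. Choose an ideal $\fa$ with $\tau^{-1}n(\fa)\tau\subset U$ for all $\tau\in\Sigma$. We discard the finitely many primes occurring in $U$, $\Sigma$ or $\fa$.

There are finitely many pairs $(\tau,m_0)$, with $\tau\in\Sigma$ and $m_0\in\fa^\vee-0$, such that $\max|c_\tau(m_0)|$ is a norm on $\Omega$. Let $\omega$ have norm one and satisfy the hypothesis. Fix one of these pairs with $|c_\tau(m_0)|=1$. We derive a contradiction when $q=\Nm\cQ$ is large. All implied constants are independent of $\omega$ and $\cQ$.

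\vskip 2mm
{\it Step 1: cutting the geodesic.} Let $t\in\fa\cQ^{-1}-\fa$ and $g=\tau n_\cQ(t)$. Then $gU=n(t)\tau U$, so
\begin{equation}\label{upper}
\int_{(0,y)}^\infty\omega_g=-F_\tau(-t,y).
\end{equation}
The integral over the rest of the geodesic is $-\int_{(0,1/y)}^\infty\omega_{wg}$. At the place $\cQ$, with $\varpi=\varpi_\cQ$, we have
$$
w\,n(t)=\begin{pmatrix}\varpi&0\\0&\varpi^{-1}\end{pmatrix}n\Bigl(\frac{-1}{\varpi^2t}\Bigr)\begin{pmatrix}(\varpi t)^{-1}&0\\ \varpi&\varpi t\end{pmatrix},
$$
and the last matrix is integral with determinant one. Write
$$
w\tau w^{-1}\diag(\varpi,\varpi^{-1})=\diag(\gamma_1,\gamma_2)\,\tau'k,\qquad\gamma_i\in K^*,\quad\tau'\in\Sigma,\quad k\in{\mathbb T}(\A)\cap U .
$$
Taking norms gives $|\gamma_1/\gamma_2|\asymp q$. It follows that
$$
wg\in\diag(\gamma_1,\gamma_2)\,\tau'\,n_\cQ(\eta/t)\,wU,
$$
where $\eta$ has valuation $-2$ at $\cQ$ and does not depend on $t$. Let $t^*\in\fa\cQ^{-1}$ be congruent to $\eta/t$ modulo the local integers at $\cQ$. Let $F'$ and $c'(m)$ be the primitive and the Fourier coefficients of $(R(w)\omega)_{\tau'}$. Applying (\ref{upper}) to $R(w)\omega$, we obtain
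\begin{equation}\label{split}
I_\omega(\tau n_\cQ(t))=-F_\tau(-t,y)+F'(-t^*,y^*),\qquad y^*=\frac{|\gamma_2/\gamma_1|}{y}\asymp\frac1{qy}.
\end{equation}

{\it Step 2: a Fourier coefficient in $t$.} Fix $0<\varepsilon<1$ and take $y=\varepsilon/\sqrt q$. Multiply (\ref{split}) by $e(m_0t)/q$, and sum over the non-zero $t\in\fa\cQ^{-1}/\fa$. For large $q$ the character $e(m_0t)$ of this group is non-trivial. We estimate the three resulting sums as $q\to\infty$.

The left side of (\ref{split}) does not depend on $t$, and it is $O(\log q)$ by (\ref{split}) and (\ref{hecke}). So it contributes $o(1)$.

The first term on the right contributes
$$
-\sum_{m\in m_0+\fa^\vee\cQ}c_\tau(m)\,\kappa(|m|y)+\frac{F_\tau(0,y)}{q}.
$$
Distinct points of $m_0+\fa^\vee\cQ$ are at distance $\gg\sqrt q$, so the sum of $\kappa(|m|y)$ over them is $O(\varepsilon^{-2})$. By (\ref{decay}), the terms with $m\ne m_0$ give $o(1)$. So this contribution is $-c_\tau(m_0)+o(1)$.

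The second term on the right contributes
$$
\frac1q\sum_mc'(m)\,\kappa(|m|y^*)\sum_{t\neq0}e(m_0t-mt^*).
$$
The inner sum is a Kloosterman sum over $\cO/\cQ$ whose first character is non-trivial. By Weil's bound \cite{W}, its absolute value is at most $2\sqrt q$. By (\ref{hecke}) and Cauchy's inequality, $\sum_{\rho\le|m|\le2\rho}|c'(m)|\ll\rho$. Summing over dyadic ranges,
$$
\sum_m|c'(m)|\,\kappa(|m|y^*)\ll1/y^*\asymp\varepsilon\sqrt q .
$$
So this contribution is $O(\varepsilon)$, with a constant independent of $\varepsilon$.

Altogether $1=|c_\tau(m_0)|\le O(\varepsilon)+o(1)$. This is impossible if we first take $\varepsilon$ small and then $q$ large.\Qed

\subsection{Generating the homology}

\begin{proposition}\label{generate}
For all but finitely many primes $\cQ$, the map $W_\cQ\to H_1(M_\bullet)$ is onto.
\end{proposition}

\Proof Consider the element
$$
\Pi=\prod_{\cP|\cN}\bigl(1-\diag(\varpi_\cP,1)\bigr)\bigl(1-\diag(1,\varpi_\cP)\bigr)
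$$
of the group ring of ${\mathbb T}(\A)$. The operator $R(\Pi)$ is injective on cusp forms. Indeed, suppose that $\omega$ is fixed by $\diag(\varpi_\cP,1)$ or by $\diag(1,\varpi_\cP)$. It is fixed by $n_\cP(t)$ for small $t$, and hence, by conjugation, for all $t$. So each $\omega_\tau$ is invariant under translations by $\fa\cP^{-k}$ for all $k$. Its Fourier coefficients then vanish, and $\omega=0$.

Let $\cQ\nmid\cN$ be a prime for which Lemma \ref{periods} holds with $\Omega=R(\Pi)H^1_\cusp(\cY_1(\cN),\C)$. Let $t,t'$ be elements of valuation $-1$ in the completion at $\cQ$, viewed also as ideles. One has $n_\cQ(t)X_\cO=\diag(t,1)X_\cQ$, since at $\cQ$ both sides are the lattice spanned by $(1,0)$ and $(t,1)$. So for $\tau\in{\mathbb T}(\A)$ the chain
$$
z=[\tau n_\cQ(t)\Pi X_\cO]-[\tau n_\cQ(t')\Pi X_\cO]
$$
lies in the image of $j$. Expand it in the chains $w_{\chi,\psi}$, defined by the same formula as before for all pairs of characters with $\chi\psi|_H=1$. The pair $(\chi,\psi)$ occurs with a coefficient divisible by
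$$
\bigl(\chi(t)-\chi(t')\bigr)\prod_{\cP|\cN}\bigl(1-\chi(\varpi_\cP)\bigr)\bigl(1-\psi(\varpi_\cP)\bigr).
$$
If this is non-zero, then $\chi$ is ramified at $\cQ$, hence so is $\psi$, and both are admissible. Therefore $z\in W_\cQ$.

Now let $\omega\in H^1_\cusp(\cY_1(\cN),\C)$ vanish on $W_\cQ$. The equalities $\langle\omega,z\rangle=0$ say that $R(\Pi)\omega$ satisfies the hypothesis of Lemma \ref{periods}. So $R(\Pi)\omega=0$, and $\omega=0$. The proposition follows from (\ref{homology}).\Qed

\section{Double elliptic units and cuspidal cohomology}

\subsection{Proof of Theorem \ref{main}}

Since (\ref{chain}) commutes, Definition \ref{def} gives
$$
\delta\,\cC_2(\cN,\cQ)=\theta_1(W_\cQ\cap\partial M_2).
$$
By Proposition \ref{basis} this lies in $(\Lambda^2\cC_1(\cN,\cQ))^H$. So $\cC_2(\cN,\cQ)\subset B_2(K_{\cN\cQ})_\Q$, by Proposition \ref{map}a) and (B2). For the same reason the kernel of $\delta$ on $\cC_2(\cN,\cQ)$ lies in $K_3(K_\cN)_\Q$. It contains $\theta_2(\partial M_3)$, so it equals $K_3(K_\cN)_\Q$ by Corollary \ref{K3}.

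By Proposition \ref{basis}, the map $\theta_1$ identifies the cokernel of $\delta$ with $W_\cQ/(W_\cQ\cap\partial M_2)$. By Lemma \ref{cycle} and (\ref{homology}), this quotient is a subspace of $H^2_\cusp(\cY_1(\cN),\Q)$. By Proposition \ref{generate}, it is the whole space for all but finitely many primes $\cQ$.\Qed

\subsection{Proof of Theorem \ref{euclid}}\label{s52}

Here $h_K=1$, $\cN=\cP$ and $\cQ=\cO$. The prime $\cP$ is totally ramified in $K_\cP$, so every non-trivial character of $G$ is admissible.

\vskip 2mm
a) Every edge of the Bianchi tessellation is $GL_2(\cO)$-equivalent to $(0,\infty)$, see \cite{C}. So the cellular $1$-chains of ${\cal X}_1(\cP)$ form the subspace of $M_1$ spanned by the symbols $[A\times B]$, where $A,B\in\cP^{-1}/\cO$ are not both zero.

We find the cycles as in Section 5.1 of \cite{G2}. The cusp $(A\times\cO;\infty)$ determines $A$ up to a unit, and lies on no edge other than $[A\times\cO]$. So a cycle involves only edges with $A,B\neq0$. These edges span a copy of $\Lambda^2\Q[G]$, on which the boundary is $s\wedge s'\mapsto s'-s$. Its kernel is the exterior square of the augmentation ideal. Thus the space of cellular $1$-cycles is $W_\cO$.

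It follows that $H_1({\cal X}_1(\cP),\Q)$ is the quotient of $W_\cO$ by the boundaries of the faces. By Proposition \ref{basis}, $\theta_1$ identifies $W_\cO$ with $\Lambda^2\cO^*_{K_\cP}\otimes\Q$. It carries the span of these boundaries to $\delta\,\cC_2(\cP)$. This proves (\ref{gon}). The inclusion $\cC_2(\cP)\subset B_2(K_\cP)_\Q$ follows from (B2).

\vskip 2mm
b) For each vertex $v$ of ${\mathbb B}_d$, choose a surjection $\lambda_v:\cO^2\to\cO$ vanishing on $v$. Cut ${\mathbb B}_d$ into ideal tetrahedra by coning from one vertex, and add up the relations of Theorem \ref{tetra}. For non-zero $x\in(\cP^{-1}/\cO)^2$ we get
$$
\beta(x):=\theta_2(x+\cO^2;\partial{\mathbb B}_d)=\sum_vr_v\,\xi(\lambda_v(x)).
$$
The real numbers $r_v$ are non-zero, have the same sign, and do not depend on $x$. The elements $\beta(x)$ span $\alpha(K_\cP)$, and are permuted by $G$. By (B3) it suffices to find, for each character $\chi$, some $x$ with $\beta(x)_\chi\ne0$.

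Let $\chi\neq1$. The sum of $\xi(a)$ over all $a\in\cP^{-1}/\cO$ is $G$-invariant, so its $\chi$-component is zero. Fix a vertex $v_0$ and a point $a\ne0$, and sum $\beta(x)_\chi$ over the affine line $\lambda_{v_0}(x)=a$. The vertices are distinct modulo $\cP$, so every other $\lambda_v$ maps this line bijectively onto $\cP^{-1}/\cO$. The sum is therefore $\Nm\cP\cdot r_{v_0}\,\xi(a)_\chi$. It is non-zero by Lemma \ref{nonzero}b).

Let $\chi=1$. There are $\Nm\cP+1$ lines through the origin in $(\cP^{-1}/\cO)^2$, so some $x$ has $\lambda_v(x)\neq0$ for all $v$. The component $\xi(a)_1$ is the same for all $a\neq0$, and is non-zero. Hence $\beta(x)_1=(\sum r_v)\,\xi(a)_1\neq0$.

\vskip 2mm
c) The vertices of ${\mathbb B}_3$ are $\infty,0,1,e^{\pi i/3}$. They are distinct modulo every prime, and the only prime of norm less than $4$ has norm $3$. The vertices of ${\mathbb B}_1$ are $\infty,0,1,i,1+i,(1+i)/2$. They are distinct modulo every odd prime, and the primes of norm less than $6$ have norm $2$ or $5$.

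In a field with $2$, $3$ or $5$ elements, a triple with sum zero has a zero entry or two equal entries. In both cases $\theta_E(a_1,a_2,a_3)=0$, since this element is skew-symmetric and invariant under $a_i\mapsto-a_i$.\Qed

\subsection{Proof of Proposition \ref{necessary}}

Let $-D$ be the discriminant of $K$, with $D>4$, and let $\chi_K$ be its quadratic character. Let $p$ be an odd prime inert in $K$, and put $\cP=(p)$. Then $[K_\cP:K]=h_K(p^2-1)/2$, and the rank of the units of $K_\cP$ is one less.

Let $\varphi$ be an odd Dirichlet character modulo $p$. The character $\chi_K\varphi$ is even and primitive, so $S_2(Dp,\chi_K\varphi)$ has a basis of newforms. Let $\pi$ be the automorphic representation of one of them. At each prime dividing $Dp$, it is a principal series with exactly one ramified character. Looking at $p$, where $\chi_K$ is unramified and non-trivial, we see that $\pi\not\cong\pi\otimes\chi_K$.

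So by \cite{La} the base change $\pi_K$ is cuspidal, and it determines $\pi$ up to the twist by $\chi_K$. It is unramified at the primes dividing $D$, since $\chi_K$ is trivial on local norms. Its conductor is therefore $\cP$. As $\pi$ has weight two, $\pi_K$ contributes to $H^2_\cusp(\cY_1(\cP),\C)$, see \cite{H}.

\vskip 2mm
For $D=43$ and $p=3$, the dimension formula of Cohen and Oesterl\'e \cite{CO} gives
$$
\dim S_2(129,\chi_K\varphi)=\frac{176}{12}-2-\frac23=12 .
$$
So $\dim H^2_\cusp\ge6$. The units of $K_\cP$ have rank $3$, so their exterior square has dimension $3$.

\vskip 2mm
Now let $D$ be large, with $r$ prime factors. By Theorem 1.1 of \cite{P}, the number of inert primes below $D^{1/6}$ tends to infinity with $D$. So we may take $p\le D^{1/6}$. The same dimension formula gives $\dim S_2(Dp,\chi_K\varphi)\ge Dp/12-O(2^r)$. Varying $\varphi$, we obtain $\gg Dp^2$ distinct representations $\pi_K$.

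Their twists by the characters $\mu$ of the class group also contribute to the cohomology. Suppose that $\pi_K\otimes\mu$ is again a base change. Then it is invariant under complex conjugation, which inverts $\mu$. So $\pi_K\otimes\mu^2\cong\pi_K$, and comparing central characters gives $\mu^4=1$. By genus theory there are at most $4^r$ such $\mu$. Hence
$$
\dim H^2_\cusp(\cY_1(\cP),\Q)\gg4^{-r}h_KDp^2,\qquad\mbox{while}\qquad\dim\Lambda^2\cO_{K_\cP}^*\otimes\Q\le h_K^2p^4 .
$$
Since $4^rh_Kp^2\ll_\varepsilon D^{5/6+\varepsilon}$, the first dimension exceeds the second for large $D$.\Qed

{\bf Remark}. The description of the cycles in Section \ref{s52} uses only that $h_K=1$. So for $K=\Q(\sqrt{-43})$ and $\cP=(3)$, the closed chains formed by the $GL_2(\cO)$-translates of $(0,\infty)$ span a space of dimension $3$. These geodesics therefore do not generate the Borel--Moore homology of $\cY_1(\cP)$. Thus the last question of \cite{G2} has a negative answer in general, even for class number one.

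\end{document}
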